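\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The critical dimension for time-optimal chattering]{Four is the critical dimension for time-optimal chattering in generic single-input systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions in which time-optimal trajectories of a generic single-input control-affine system can have infinitely many switchings. In dimension three we prove that, for an open and dense set of systems, every time-optimal trajectory has finitely many switchings, and that their number is uniformly bounded near every point. In every dimension $n\ge4$ we exhibit an open set of systems each of which has a time-optimal trajectory with infinitely many switchings. These results answer the questions on generic systems in the first problem of Agrachev's list of open problems.
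\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Single-input systems and the finiteness of switchings}
Let $M$ be a smooth manifold of dimension $n$, and let $\Vect(M)$ be the space of its $C^\infty$ vector fields. A pair $(f_0,f_1)\in\Vect(M)^2$ defines the control system
\begin{equation}\label{eq:sys}
\dot q=f_0(q)+uf_1(q),\qquad q\in M,\quad u\in[-1,1].
\end{equation}
Its \emph{admissible trajectories} are the absolutely continuous solutions $q:[0,T]\to M$ corresponding to measurable controls. Such a trajectory is \emph{time-optimal} if no admissible trajectory joins $q(0)$ to $q(T)$ in a time smaller than $T$.

Without assumptions on the pair, optimal controls can be arbitrary measurable functions \cite{Sus86}. Even for a polynomial system in $\R^3$ they may \emph{chatter}, that is, switch infinitely many times in finite time \cite{Fuller}. The regularity problem asks how much of this behavior remains for \emph{generic} pairs, by which we mean pairs in a suitable open and dense subset of $\Vect(M)^2$ for the Whitney $C^\infty$ topology. For $n=2$, generic systems do not chatter \cite{Sus82,BP}. In \cite[Problem I.A]{Agr}, Agrachev asks the following questions.
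\begin{itemize}
\item[(Q1)] For a generic pair in dimension $3$, does each time-optimal trajectory have finitely many switchings?
\item[(Q2)] For a generic pair in dimension $3$, does each point have a neighborhood in which the number of switchings of time-optimal trajectories is bounded?
\item[(Q3)] Is there a dimension from which time-optimal chattering cannot be removed by a small perturbation of the pair?
\end{itemize}
He singles out the three-dimensional case as the most interesting part of the problem. As for (Q3), chattering solutions of the Pontryagin maximum principle that survive perturbations were found by Kupka \cite{Kupka} and by Zelikin and Borisov \cite{ZB}, but their optimality was not known. Boarotto and Sigalotti \cite{BS} proved that the switching set of an extremal of a generic system is countable, and they record both the three-dimensional problem and the optimality problem as open.

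\subsection{Switching times along time-optimal trajectories}
We follow the terminology of \cite{Agr}.

\begin{defi}
A \emph{switching time} of an admissible trajectory $q:[0,T]\to M$ is a time $t\in(0,T)$ such that $q(\cdot)$ is not $C^\infty$ on any neighborhood of $t$. For $\bar q\in M$, let $\mathrm{sw}(\bar q)$ be the least integer $k$ such that all time-optimal trajectories contained in some fixed neighborhood of $\bar q$ have at most $k$ switching times. If there is no such integer, set $\mathrm{sw}(\bar q)=\infty$.
\end{defi}

Our two main results answer all three questions affirmatively, and leave no dimension undecided.

\begin{theorem}\label{t:three}
Let $\dim M=3$. There is an open and dense set $\mc V\subset\Vect(M)^2$ such that the following holds for every $(f_0,f_1)\in\mc V$.
\begin{itemize}
\item[i)] For every $\bar q\in M$ there are a neighborhood $U$ of $\bar q$ and $\tau>0$ such that every time-optimal trajectory starting in $U$ and of duration at most $\tau$ has at most $148$ switching times.
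\item[ii)] Every time-optimal trajectory has finitely many switching times.
\item[iii)] $\mathrm{sw}(\bar q)<\infty$ for every $\bar q\in M$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:four}
Let $\dim M\ge4$. There is a set $\mc W\subset\Vect(M)^2$, open in the $C^4$ topology and dense in the $C^0$ topology, such that every $(f_0,f_1)\in\mc W$ has a time-optimal trajectory whose switching times accumulate, from both sides, at an interior time. This trajectory is the only time-optimal one between its endpoints.
\end{theorem}

\begin{remark}
The constant $148$ does not depend on the system, and we have not tried to optimize it. Statement iii) does not follow from i) alone, because an optimal trajectory may spend a long time near an equilibrium. Optimality in Theorem~\ref{t:four} is global: the competitors are all admissible trajectories in $M$.
\end{remark}

The threshold has a simple explanation. Stable chattering takes place at covectors that annihilate $f_1$ and the six brackets of lengths two, three and four. These are seven conditions on the projectivized cotangent bundle, whose dimension is $2n-1$, so they can be met stably as soon as $n\ge4$. We prove that the resulting extremals are optimal by a coercivity estimate that is uniform over their infinitely many arcs.

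For $n=3$ at most five conditions can hold at once. We show that a second-order necessary condition, valid for arbitrary measurable controls, prescribes the sign of a certain average along all but $2n$ of the bang arcs, up to a small error. The maximum principle prescribes the sign of another average. Comparing the two on neighboring arcs bounds the number of arcs near every covector that occurs generically.

\subsection{Structure of the paper}
Section~\ref{sec:prev} fixes the notation and compares our results with earlier ones. Section~\ref{sec:second} establishes the second-order condition. Section~\ref{sec:tame} bounds the number of switchings near a covector satisfying explicit nondegeneracy conditions. These two sections hold in every dimension and do not use genericity. Theorem~\ref{t:three} is proved in Section~\ref{sec:proof}. Section~\ref{sec:four}, which depends only on Section~\ref{sec:prev}, proves Theorem~\ref{t:four}.

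\section{Previous results and consequences of Theorems~\ref{t:three} and \ref{t:four}}\label{sec:prev}

\subsection{Notations}
Let $f_\pm=f_0\pm f_1$. For a word $I=(i_1\cdots i_d)$ in the letters $0,1,+,-$, put
\[
f_I=[f_{i_1},\dots,[f_{i_{d-1}},f_{i_d}]\dots],\qquad h_I(\lambda)=\langle\lambda,f_I(q)\rangle,\quad\lambda\in T_q^*M,
\]
where $[X,Y]=DY\,X-DX\,Y$. With a control $u$ we associate the weights
\[
\mu=\tfrac12(1+u),\qquad\nu=\tfrac12(1-u),
\]
so that \eqref{eq:sys} reads $\dot q=\mu f_++\nu f_-$.

An \emph{extremal lift} of a trajectory with control $u$ is a nowhere vanishing solution $\lambda(t)\in T^*_{q(t)}M$ of the Hamiltonian system $\dot\lambda=\vec h_0+u\vec h_1$ such that $uh_1=|h_1|$ almost everywhere. Functions on $T^*M$ are evaluated along the lift without change of notation. Thus
\[
\dot h_I=h_{0I}+uh_{1I}=\mu h_{+I}+\nu h_{-I}.
\]
Since $[f_+,f_-]=-2f_{01}$, the Jacobi identity gives $f_{+-01}=f_{-+01}$, and likewise $f_{1001}=f_{0101}$. We abbreviate
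\begin{gather*}
\vf=h_1,\qquad\psi=h_{01},\qquad A=h_{+01},\qquad B=h_{-01},\\
P=h_{++01},\qquad R=h_{+-01},\qquad S=h_{--01}.
\end{gather*}
Along an extremal lift,
\begin{equation}\label{eq:ode}
\dot\vf=\psi,\qquad\dot\psi=\mu A+\nu B,\qquad\dot A=\mu P+\nu R,\qquad\dot B=\mu R+\nu S.
\end{equation}
The derivative of a Lipschitz function vanishes almost everywhere on its zero set. Hence
\begin{equation}\label{eq:sing}
\mu A+\nu B=0\quad\text{a.e. on }\{\vf=0\}.
\end{equation}

Two symmetries preserve extremality and optimality. \emph{Reflection} replaces $(f_1,u)$ by $(-f_1,-u)$. \emph{Time reversal} replaces $(f_0,f_1,\lambda,t)$ by $(-f_0,-f_1,-\lambda,-t)$. They send $(\vf,\psi,A,B,P,R,S)$ respectively to
\[
(-\vf,-\psi,-B,-A,-S,-R,-P)\qquad\text{and}\qquad(\vf,-\psi,A,B,-P,-R,-S).
\]

\subsection{Previous results}
The local structure of time-optimal trajectories in dimension three has been studied one bracket configuration at a time \cite{Bressan,SusEnv,Sch,KS,AS,Sig}. As summarized in \cite{Agr}, for a generic pair one has $\mathrm{sw}=2$ outside a two-dimensional stratified set and, by the work of Agrachev and Sigalotti \cite{AS}, $\mathrm{sw}\le4$ outside a one-dimensional one. Sigalotti \cite{Sig} excluded chattering in further configurations. These results leave out the curves along which $f_{+01}$ and $f_{-01}$ both lie in the plane spanned by $f_1$ and $f_{01}$, as well as isolated points of higher degeneracy; see \cite[Section 6]{BS}.

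A result valid at all points is due to Boarotto and Sigalotti. Say that a point of non-smoothness of a trajectory has \emph{order} $0$ if it is isolated among such points, and order $k$ if it becomes isolated once the points of order less than $k$ are removed. The non-isolated points are called \emph{Fuller times}.

\begin{theorem}[\cite{BS}]
For a generic pair, every Fuller time of an extremal trajectory has order at most $(n-1)^2$. If $n=3$ and the trajectory is time-optimal, the order is at most $2$.
\end{theorem}

Theorem~\ref{t:three} shows that for $n=3$ switching times of optimal trajectories do not accumulate at all. Theorem~\ref{t:four} shows that Fuller times of order one cannot be excluded for any $n\ge4$. We do not determine whether higher orders occur stably.

Bounding switchings through the index of the second variation is an idea of Agrachev and Gamkrelidze \cite{AG}, and it is the main tool of \cite{AS,Sig}. The version in Section~\ref{sec:second} requires neither a bang-bang structure nor uniqueness of the lift. To dispense with uniqueness we use an index condition for abnormal problems of the kind proved by Arutyunov \cite{Aru}.

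\subsection{Chattering extremals and their optimality}
The mechanism that produces stable chattering extremals at a set of codimension seven is due to Kupka \cite{Kupka} and to Zelikin and Borisov \cite{ZB}. See also \cite{Iva} for a recent construction of chattering solutions of differential inclusions. Lemma~\ref{l:exist} below is a quantitative form of this known mechanism.

The book \cite{ZB} also constructs optimal chattering syntheses around singular arcs of second order. Generic systems, however, have no such arcs \cite{BK}. Recent sufficient conditions for broken extremals, such as those of \cite{AM}, assume finitely many arcs. The new point in Theorem~\ref{t:four} is the optimality statement, Proposition~\ref{p:opt}. Its proof applies a nonlinear form of Goh's transformation \cite{Goh} twice.

\section{Second-order conditions along a time-optimal trajectory}\label{sec:second}

Fix a time-optimal trajectory $q:[0,T]\to M$ and a control $u$ generating it. For $(a,b)$ close to $(\mu,\nu)$ in $L^\infty([0,T],\R^2)$, let $E(a,b)$ be the value at time $T$ of the solution of $\dot x=af_++bf_-$ with $x(0)=q(0)$. We read $E$ in a chart centered at $q(T)$, so that it is a smooth map with values in $\R^n$. Put $\Theta(a,b)=\int_0^T(a+b)$.

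If $a,b\ge0$, then $x(\cdot)$ is a reparametrization of an admissible trajectory of duration $\Theta(a,b)$. Hence $(\mu,\nu)$ locally minimizes $\Theta$ on $\{a,b\ge0,\ E=0\}$. Small variations in the space
\[
V=\{(\alpha\mu,\beta\nu)\mid\alpha,\beta\in L^\infty([0,T])\},
\]
with $|\alpha|,|\beta|\le1$, respect the sign constraints. Derivatives of $E$ are taken at $(\mu,\nu)$ unless otherwise stated.

\begin{lemma}\label{l:mult}
There is an extremal lift $\lambda(\cdot)$ such that every $(n+1)$-dimensional subspace of $V$ contains a vector $x\ne0$ with
\begin{equation}\label{eq:index}
dE(x)=0,\qquad\langle\lambda(T),D^2E(x,x)\rangle\le0.
\end{equation}
\end{lemma}

\begin{proof}
Fix a finite-dimensional subspace $V_0\subset V$, with a Euclidean norm, and finitely many $d_1,\dots,d_N\in L^\infty([0,T],\R^2)$ with nonnegative components. For $z=(x,y)\in V_0\times[0,\infty)^N$, evaluate $E$ and $\Theta$ at $(\mu,\nu)+x+\sum y_id_i$. Let $z_k$ minimize
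\[
\Theta+k|E|^2+|z|^4
\]
on $\{|z|\le r\}$, with $r$ small. The minimum is at most $T$. So any cluster point $z$ of $(z_k)$ satisfies $E=0$ and $\Theta+|z|^4\le T$, and optimality gives $z=0$. Thus $z_k\to0$.

Let $(p_k,c_k)$ be the vector $(-2kE(z_k),1)$ divided by its norm. Along a subsequence it converges to a unit vector $(p,c)$ with $c\ge0$. The first-order conditions at $z_k$ give in the limit
\begin{equation}\label{eq:first}
\langle p,dE(x)\rangle=c\,\Theta(x)\quad(x\in V_0),\qquad\langle p,dE(d_i)\rangle\le c\,\Theta(d_i).
\end{equation}
Let $W\subset V_0$ have dimension $n+1$, and choose a unit vector $x_k\in W\cap\ker d_{z_k}E$. The second-order condition at $z_k$ reads $\langle p_k,D^2_{z_k}E(x_k,x_k)\rangle\le o(1)$. A cluster point $x\in W$ of $(x_k)$ therefore satisfies \eqref{eq:index} with $p$ in place of $\lambda(T)$.

The unit vectors $(p,c)$, $c\ge0$, with these first- and second-order properties form a nonempty compact set, which decreases when $V_0$ and the family $\{d_i\}$ increase. Hence one vector $(p,c)$ works for all choices. Testing \eqref{eq:first} on $x=(\mu,\nu)$ shows that $p\ne0$. Let $\lambda(\cdot)$ solve the Hamiltonian system with $\lambda(T)=p$. Since $\langle p,dE(a,b)\rangle=\int(ah_++bh_-)$, condition \eqref{eq:first} says that $h_\pm\le c$ and $\mu(h_+-c)=\nu(h_--c)=0$ almost everywhere. So $\lambda(\cdot)$ is an extremal lift.
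\end{proof}

We call such a lift \emph{distinguished}. Its positive multiples are distinguished too. We write $\supp\nu$ for the support of the measure $\nu\,dt$.

\begin{proposition}\label{p:second}
For every compact set $K\subset T^*M$ there is $C_K>0$ with the following property. Let $\lambda(\cdot)$ be a distinguished lift of a time-optimal trajectory, and let $J$ be a time interval with $|J|\le1$ and $\lambda(J)\subset K$. Then the interior of $J$ contains at most $n$ non-overlapping compact intervals $I$ with endpoints in $\supp\nu$ and such that
\begin{equation}\label{eq:unstable}
\int_I\mu B>C_K|J|\Big(\int_I\mu\Big)^2.
\end{equation}
The same holds with $(\mu,\nu,B)$ replaced by $(\nu,\mu,-A)$.
\end{proposition}

\begin{proof}
Let $\Phi_t$ be the local flow of the reference control from time $0$ to time $t$. Put
\[
Y_t=(\Phi_t^{-1})_*f_-,\qquad Z_t=(\Phi_t^{-1})_*f_{01},\qquad\sigma(X,X')=\langle\lambda(0),[X,X'](q(0))\rangle.
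\]
Then $\dot Y_t=-2\mu Z_t$ and $\sigma(Z_t,Y_t)=-B(t)$. Moreover,
\begin{equation}\label{eq:kernel}
|\sigma(Z_s,Z_t)|\le C|t-s|\qquad(s,t\in J),
\end{equation}
with $C$ depending only on $K$. Indeed, this quantity vanishes for $t=s$, and it can be computed at $\lambda(s)$ using only the flow from time $s$ to time $t$.

Let $\eta$ be a Lipschitz function supported in the interior of $J$ such that $x=(0,\dot\eta)\in V$. If $dE(x)=0$, the formula for the Hessian of the endpoint map \cite[Section 20.3]{ASbook} gives
\[
\langle\lambda(T),D^2E(x,x)\rangle=Q(\eta):=\iint_{s<t}\dot\eta(s)\dot\eta(t)\,\sigma(Y_s,Y_t)\,ds\,dt.
\]
We have $\int_0^t\dot\eta Y_s\,ds=\eta(t)Y_t+2W_t$, where $W_t=\int_0^t\mu\eta Z_s\,ds$. Hence $Q(\eta)=2\int\dot\eta\,\sigma(W_t,Y_t)\,dt$, and a second integration by parts yields
\begin{equation}\label{eq:Q}
Q(\eta)=2\int\mu B\eta^2+4\iint_{s<t}(\mu\eta)(s)\,(\mu\eta)(t)\,\sigma(Z_s,Z_t)\,ds\,dt.
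\end{equation}
This identity does not use $dE(x)=0$. Its right-hand side extends $Q$ to bounded measurable functions, continuously for bounded almost everywhere convergence.

Take $C_K=(n+1)C$, and suppose that $I_0,\dots,I_n$ are intervals as in the statement. By \eqref{eq:kernel}, \eqref{eq:Q} and the Cauchy--Schwarz inequality,
\[
Q\Big(\sum_jc_j\mathbf 1_{I_j}\Big)\ge2\sum_jc_j^2\bigg(\int_{I_j}\mu B-C_K|J|\Big(\int_{I_j}\mu\Big)^2\bigg).
\]
So $Q$ is positive definite on the span of the functions $\mathbf 1_{I_j}$.

For $t\in\supp\nu$, let $\rho_t^r$ be the function $\nu\mathbf 1_{(t-r,t+r)}$ divided by its integral. If $I_j=[s_j,t_j]$, let $\eta_j^r$ be the compactly supported primitive of $\rho^r_{s_j}-\rho^r_{t_j}$. Then $(0,\dot\eta_j^r)\in V$, and $\eta_j^r\to\mathbf 1_{I_j}$ boundedly and almost everywhere as $r\to0$. For small $r$ the functions $\eta_j^r$ thus span a space of dimension $n+1$ on which $Q$ is positive definite. This contradicts \eqref{eq:index}. The last assertion follows by reflection.
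\end{proof}

\section{Switchings near a tame covector}\label{sec:tame}

Let $\Delta=PS-R^2$, let $\Delta_\pm$ be the derivative of $\Delta$ along $\vec h_\pm$, and put
\[
\Gamma=P\Delta_--R\Delta_+.
\]

\begin{defi}\label{d:tame}
A covector $\bar\lambda\in T^*M$ is \emph{tame} if, possibly after reflection, one of the following holds at $\bar\lambda$:
\begin{itemize}
\item[(T0)] $(\vf,\psi)\ne0$;
\item[(T1)] $B\ne0$ and $(A,P,h_{+++01},h_{++++01})\ne0$;
\item[(T2)] $A=B=0$, $PS\ne0$ and $(\Delta,\Gamma)\ne0$;
\item[(T3)] $A=B=P=0$ and $RS\,h_{+++01}\ne0$.
\end{itemize}
\end{defi}

This section is devoted to the following bound.

\begin{theorem}\label{t:local}
For every tame covector $\bar\lambda$ there are a neighborhood $\mc U$ of $\bar\lambda$ and $\tau>0$ such that every time-optimal trajectory of duration $T\le\tau$ with a distinguished lift contained in $\mc U$ has at most $40n+28$ switching times.
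\end{theorem}

In case (T0) the function $\vf$ has at most one zero when $\mc U$ is small, so there is at most one switching. We assume from now on that one of (T1)--(T3) holds.

A bar denotes a value at $\bar\lambda$, and the constants in $O(\cdot)$ depend only on such values. We first fix a small $\eps>0$. Next we choose a compact neighborhood $\mc U$ on which $|h_I-\bar h_I|\le\eps$ for all words of length at most six. Finally we choose a small $\tau\le1$ with $C_{\mc U}\tau\le\eps$. We fix a trajectory and a lift as in the statement.

\subsection{Bang arcs}
A \emph{positive} (respectively, \emph{negative}) \emph{arc} is a maximal open subinterval of $(0,T)$ on which $u=1$ (respectively, $u=-1$) almost everywhere. These are the \emph{bang arcs}, and they cover $\{\vf\ne0\}\cap(0,T)$. A bang arc is \emph{inner} if its closure lies in $(0,T)$.

The function $\vf$ vanishes at every endpoint $t\in(0,T)$ of a bang arc. We call $t$ \emph{transversal} if $\psi(t)\ne0$. In that case $t$ is also an endpoint of a bang arc of the opposite sign.

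Let $(t_0,t_1)$ be an inner arc, and put $p_i=|\psi(t_i)|$. If the arc is positive and has length $\ell$, then
\begin{equation}\label{eq:pos}
\int_{t_0}^{t_1}A=-(p_0+p_1),\qquad p_0-p_1=\frac{P^*\ell^2}6,\qquad A(t_1)=-\frac{2p_1}\ell+\frac{P^*\ell}3.
\end{equation}
If it is negative and has length $m$, then
\begin{equation}\label{eq:neg}
\int_{t_0}^{t_1}B=p_0+p_1,\qquad p_1-p_0=\frac{S^*m^2}6,\qquad B(t_0)=\frac{2p_0}m-\frac{S^*m}3.
\end{equation}
Here a star denotes the value at some point of the arc, which may change at each occurrence. In each line, the second identity is the trapezoidal rule applied to $\int\psi=0$, and the third is Taylor's formula for $\vf$.

\begin{defi}
An inner positive arc of length $\ell$ is \emph{stable} if the mean of $B$ over it is at most $\eps\ell$. An inner negative arc of length $m$ is \emph{stable} if the mean of $A$ over it is at least $-\eps m$. The other inner arcs are \emph{unstable}.
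\end{defi}

By Proposition~\ref{p:second}, \emph{there are at most $n$ unstable arcs of each sign}. This is the only consequence of optimality used in this section, besides extremality. It is invariant under both symmetries.

\begin{proposition}\label{p:bang}
There are at most $10n+6$ inner arcs.
\end{proposition}

We treat the three cases in turn. The first is close to the situations studied in \cite{AS,Sig}.

\begin{proof}[Proof in case \textup{(T1)}]
If $\bar B>0$, all inner positive arcs are unstable, so there are at most $n$ of them. On an inner negative arc $\vf$ is strictly convex, so the arc is immediately followed by a positive one. There are thus at most $2n+1$ inner arcs.

Let $\bar B<0$. By \eqref{eq:neg} there is no inner negative arc. After removing the initial and final negative arcs, if any, we are left with an interval $J$ on which $\vf\ge0$. Each inner positive arc lies in $J$. With at most two exceptions it has $p_0=p_1=0$, and then it contains a zero of $A$ by \eqref{eq:pos}. It suffices to show that $A$ has at most three zeros in $J$.

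Write $(A_0,\dots,A_3)=(A,P,h_{+++01},h_{++++01})$, and let $k$ be the least index with $\bar A_k\ne0$. We may assume $k\ge1$. By \eqref{eq:sing}, almost everywhere on $J$ either $\nu=0$ or $\nu=\mu A/|B|$. Hence $\nu=O(|A|)$ and $\mu\ge1/2$. The vector $x=(A_0,\dots,A_{k-1})$ therefore solves
\[
\dot x=(\mu N+G(t))x+\mu A_ke,
\]
where $N$ is the upper shift matrix, $G$ is bounded and lower triangular, and $e$ is the last basis vector.

Let $L(t)$ be the solution, equal to the identity at the left end of $J$, of
\[
\dot L=\mu(NL-LN)+DL-LG,\qquad D=\mathrm{diag}\big(G-\mu(NL-LN)\big).
\]
When $L$ is unipotent and lower triangular, the right-hand side is strictly lower triangular. So $L$ stays in this class, and it exists on $J$ if $\tau$ is small. The vector $y=Lx$ satisfies
\[
y_0=A,\qquad\dot y_j=D_{jj}y_j+\mu y_{j+1}\quad(0\le j<k),\qquad\text{where }y_k:=A_k.
\]
Using an integrating factor, we see that between two zeros of $y_j$ there is a zero of $y_{j+1}$. Since $y_k$ does not vanish, $A$ has at most $k\le3$ zeros.
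\end{proof}

For case (T2), put $c=\min(|\bar P|,|\bar S|)/7$. By the first two identities in \eqref{eq:pos} and \eqref{eq:neg}, the mean of $A$ on an inner positive arc is at most $-c\ell$, and the mean of $B$ on an inner negative arc is at least $cm$.

Suppose that a stable positive arc of length $\ell$ is immediately followed by a stable negative arc of length $m$. By \eqref{eq:ode}, in passing from the first arc to the second, the means of $A$ and $B$ increase by $\frac12(\bar P\ell+\bar Rm)$ and $\frac12(\bar R\ell+\bar Sm)$, up to errors of at most $\frac\eps2(\ell+m)$. By stability these increments are at least $c\ell-\eps m$ and $cm-\eps\ell$. If $3\eps\le c$, we obtain
\begin{equation}\label{eq:pm}
(\bar R+3\eps)m\ge(c-\bar P)\ell,\qquad(\bar R+3\eps)\ell\ge(c-\bar S)m.
\end{equation}
In the same way, if a stable negative arc of length $m$ is immediately followed by a stable positive arc of length $\ell'$, then
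\begin{equation}\label{eq:mp}
(\bar R-3\eps)m\le-(c+\bar P)\ell',\qquad(\bar R-3\eps)\ell'\le-(c+\bar S)m.
\end{equation}

\begin{lemma}\label{l:triple}
In case \textup{(T2)} there are no three consecutive adjacent stable arcs.
\end{lemma}

\begin{proof}
We use only $\bar P\bar S\ne0$. By reflection, assume that the arcs have signs $+,-,+$ and lengths $\ell,m,\ell'$.

If $\bar R\ne0$, time reversal lets us assume $\bar R>0$. Then \eqref{eq:mp} forces $\bar P,\bar S<-c$. Multiplying the two inequalities in \eqref{eq:mp}, and those in \eqref{eq:pm}, gives
\[
(\bar R-3\eps)^2\le(|\bar P|-c)(|\bar S|-c),\qquad(\bar R+3\eps)^2\ge(|\bar P|+c)(|\bar S|+c).
\]
These are incompatible for small $\eps$.

If $\bar R=0$, time reversal lets us assume $\bar S<0$. Let $t$ be the first junction and $p=|\psi(t)|$. The first arc is stable and $|\dot B|\le\eps$ on it, so $B(t)\le2\eps\ell$. By \eqref{eq:neg},
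\[
\frac{2p}m+\frac{|S^*|m}3\le2\eps\ell,
\]
whence $m=O(\eps\ell)$ and $p=O(\eps^2\ell^2)$. The second identity in \eqref{eq:pos} now forces $\bar P>0$, and the third gives $A(t)\ge\bar P\ell/4$. Along the middle arc $A$ changes by at most $\eps m$, and along the last arc it increases. So $A>0$ on the last arc, which contradicts the first identity in \eqref{eq:pos}.
\end{proof}

\begin{lemma}\label{l:pair}
In case \textup{(T2)} there is at most one pair of adjacent stable arcs such that $\psi$ vanishes at both outer endpoints.
\end{lemma}

\begin{proof}
By \eqref{eq:pos} and \eqref{eq:neg}, such a pair with signs $+,-$ requires $\bar P,\bar S<0$, and one with signs $-,+$ requires $\bar P,\bar S>0$. By time reversal we may assume that $\bar P=-\alpha^2$ and $\bar S=-\beta^2$ with $\alpha,\beta>0$, and that all such pairs have signs $+,-$.

If a pair exists, \eqref{eq:pm} gives $\bar R+3\eps\ge\sqrt{(\alpha^2+c)(\beta^2+c)}$. For small $\eps$ this implies $\bar R>\alpha\beta$. The function $\theta=A/\alpha+B/\beta$ satisfies
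\[
\dot\theta=(\bar R-\alpha\beta)\Big(\frac\mu\beta+\frac\nu\alpha\Big)+O(\eps).
\]
Hence $\dot\theta$ is bounded below on $[0,T]$ by a positive constant independent of $\eps$.

Consider a pair with lengths $\ell,m$ and junction $t$. We have $|\psi(t)|=-P^*\ell^2/6=-S^*m^2/6$, and therefore
\[
\beta m=\alpha\ell+O(\eps\ell),\qquad A(t)=-\tfrac23\alpha^2\ell+O(\eps\ell),\qquad B(t)=\tfrac23\beta^2m+O(\eps\ell).
\]
Thus $\theta(t)=O(\eps\min(\ell,m))$, and $\theta$ vanishes in $(t-\ell,t+m)$. Distinct pairs give disjoint intervals, and $\theta$ has at most one zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bang} in case \textup{(T2)}]
Since $P$ and $S$ do not vanish, every inner arc has $p_0\ne p_1$, and so has a transversal endpoint. Group the stable arcs into maximal chains of arcs joined at transversal endpoints. By Lemma~\ref{l:triple}, each chain has at most two arcs.

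A chain with no transversal outer endpoint is a pair as in Lemma~\ref{l:pair}. Every other chain shares an endpoint with a bang arc that is unstable or not inner. Such arcs have at most $4n+2$ endpoints in $(0,T)$. So there are at most $4n+3$ chains, and at most $2(4n+3)+2n$ inner arcs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bang} in case \textup{(T3)}]
By time reversal, assume $\bar R<0$. Fix a small $\kappa>0$ depending only on $\bar\lambda$, take $\eps$ much smaller than $\kappa$, and consider the sector
\[
\mc C=\{(A,B)\mid B<0,\ A+\kappa B<0\}.
\]
We make three observations.

(a) \emph{A stable positive arc ends in $\mc C$.} Indeed, at its right endpoint $A\le\eps\ell/3$ by \eqref{eq:pos}, while stability gives $B\le\eps\ell+(\bar R+\eps)\ell/2\le-|\bar R|\ell/4$.

(b) \emph{As long as $\vf\ge0$, the pair $(A,B)$ cannot leave $\mc C$; moreover $\nu\le\kappa$ and $P$ is strictly monotone.} Indeed, in $\mc C$ we have $\nu=0$ or, by \eqref{eq:sing}, $\nu=\mu A/|B|\le\kappa$. Hence $\dot B\le-|\bar R|/2$ and $\dot A+\kappa\dot B\le\eps-\kappa|\bar R|/2<0$. Also, $\dot P=\mu h_{+++01}+\nu h_{-++01}$ has the sign of $\bar h_{+++01}$.

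(c) \emph{An inner negative arc starting in $\mc C$ is unstable.} Indeed, at its left endpoint \eqref{eq:neg} and $B<0$ give $|B|\le|\bar S|m$, so $A\le\kappa|\bar S|m$. The mean of $A$ is then at most $\kappa|\bar S|m+(\bar R+\eps)m/2<-\eps m$.

Remove from $(0,T)$ the closures of the negative arcs that are unstable or not inner. At most $n+1$ intervals remain. Let $J$ be one of them, and let $t_1$ be the right endpoint of a stable positive arc in $J$. Let $t_2\ge t_1$ be maximal such that $\vf\ge0$ on $[t_1,t_2]$.

We claim that $t_2=\sup J$. By (a) and (b), no negative arc meets $(t_1,t_2)$, and $(A,B)(t_2)\in\mc C$. Suppose that $t_2<T$. Since $B<0$ near $t_2$, by \eqref{eq:neg} no inner negative arc is contained in a small neighborhood of $t_2$. So negative arcs do not accumulate at $t_2$, and by maximality one of them starts there. By (c) it is one of the removed arcs, which proves the claim.

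Consequently, every inner positive arc in $(t_1,t_2)$ that does not end at $t_2$ has $p_0=p_1=0$. It contains a zero of $P$ by \eqref{eq:pos}, so by (b) there is at most one such arc. Thus each stable positive arc in $J$ is followed in $J$ by at most two others, and $J$ contains at most three of them.

In all, there are at most $3(n+1)+n$ inner positive arcs. By \eqref{eq:neg}, either all inner negative arcs have a transversal right endpoint or all have a transversal left endpoint, according to the sign of $\bar S$. Hence there are at most $4n+4$ of them. The total is at most $8n+7\le10n+6$.
\end{proof}

\subsection{Singular intervals}
It remains to study the trajectory between its bang arcs.

\begin{lemma}\label{l:singular}
Let $\vf\equiv0$ on an open interval $J$. Then $A=B=0$ at each switching time in $J$, and there are at most two times in $J$ at which $A=B=0$.
\end{lemma}

\begin{proof}
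Near a time at which $(A,B)\ne0$, equation \eqref{eq:sing} implies $A\ne B$ and $u=(A+B)/(B-A)$. The lift then solves a smooth autonomous differential equation, so it is smooth. This proves the first assertion, for any extremal lift.

In case (T1), $B$ does not vanish. In the other cases, let $t_1<t_2$ be two zeros of $(A,B)$ in $J$, and put $\ell=t_2-t_1$. By \eqref{eq:ode},
\begin{equation}\label{eq:ker}
\begin{pmatrix}\bar P&\bar R\\\bar R&\bar S\end{pmatrix}\int_{t_1}^{t_2}\begin{pmatrix}\mu\\\nu\end{pmatrix}dt=O(\eps\ell).
\end{equation}
This is impossible if $\bar\Delta\ne0$, which includes case (T3). We are left with case (T2), with $\bar\Delta=0$ and $\bar\Gamma\ne0$.

Put $a=B-(R/P)A$ and $b=\Delta-(\Delta_+/P)A$. From \eqref{eq:ode} and $\dot\Delta=\mu\Delta_++\nu\Delta_-$ we get
\begin{equation}\label{eq:ab}
\dot a=\nu b/P+O(|A|),\qquad\dot b=\nu\Gamma/P+O(|A|).
\end{equation}
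Since $a(t_1)=0$ and $b,A=O(\eps)$, we have $a=O(\eps\ell)$ on $[t_1,t_2]$. Equation \eqref{eq:sing} can be written as $A\dot A=-P\nu a$, so $A=O(\sqrt\eps\,\ell)$ on $[t_1,t_2]$.

Let $s(t)=\int_{t_1}^t\nu$ and $g=\bar\Gamma/\bar P\ne0$. The first row of \eqref{eq:ker} shows that $s(t_2)\ge c'\ell$, with $c'>0$ independent of $\eps$. The second equation in \eqref{eq:ab} gives
\[
b(t)=b(t_1)+g\,s(t)+O(\sqrt\eps\,\ell).
\]
Insert this in the first equation and integrate, using $a(t_1)=a(t_2)=0$ and $\int\nu s=s(t_2)^2/2$. We find
\[
b(t_1)=-\tfrac12g\,s(t_2)+O(\sqrt\eps\,\ell),\qquad b(t_2)=\tfrac12g\,s(t_2)+O(\sqrt\eps\,\ell).
\]
Hence $g\,b(t_1)<0<g\,b(t_2)$. If there were three zeros, the middle one would satisfy both inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $N\le10n+6$ be the number of inner arcs. The bang arcs have at most $2N+2$ endpoints in $(0,T)$. The complement of their closures consists of at most $N+1$ open intervals, on which $\vf\equiv0$. By Lemma~\ref{l:singular} there are at most $4N+4\le40n+28$ switching times.
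\end{proof}

\section{Proof of Theorem~\ref{t:three}}\label{sec:proof}

In this section $n=3$. We begin by defining the set $\mc V$.

\begin{proposition}\label{p:generic}
The pairs with the following three properties form an open and dense set $\mc V\subset\Vect(M)^2$.
\begin{itemize}
\item[(G1)] If $f_+(q)=0$, then $f_1,f_{01},f_{+01}$ are linearly independent at $q$, the eigenvalues of $Df_+(q)$ are simple, and two of them have the same real part only if they are conjugate. The same holds with $+$ replaced by $-$.
\item[(G2)] If $f_0(q)\wedge f_1(q)=0$, no nonzero $\lambda\in T_q^*M$ satisfies $\vf=\psi=A=B=0$.
\item[(G3)] Every nonzero covector is tame.
\end{itemize}
\end{proposition}

\begin{proof}
A covector is not tame exactly when it satisfies $\vf=\psi=0$ and, possibly after reflection, one of the systems
\begin{align}
&A=P=h_{+++01}=h_{++++01}=0,\label{eq:N1}\\
&A=B=P=RS\,h_{+++01}=0,\label{eq:N2}\\
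&A=B=\Delta=\Gamma=0.\label{eq:N3}
\end{align}
If $P=0$ in \eqref{eq:N3}, then $R=0$ and \eqref{eq:N2} holds. So in counting dimensions we may assume $P\ne0$ in \eqref{eq:N3}.

By compactness of the sphere of covectors, the $5$-jets of pairs at $q$ that violate one of (G1)--(G3) form a closed semialgebraic set, which does not depend on the coordinates. If its codimension is at least $4$, Thom's transversality theorem (see \cite[Part I, \S1.3]{GM}) shows that the pairs whose jets avoid it form an open and dense set. We check this bound.

The jets violating (G1) have codimension at least $4$, since $f_\pm(q)=0$ gives three conditions and the degeneracy of the linear part gives another. Discard these jets. Then $\vf=\psi=A=0$ implies $f_+(q)\ne0$. It now suffices to show that each remaining violation has codimension at least $6$ in the product of the jet space with the two-dimensional sphere of covectors.

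The equation $\vf=0$ is one condition on $\lambda$ and the values $f_\pm(q)$. Fix these data. If $J$ is a word with $i$ letters $+$ and $j$ letters $-$, induction shows that, in coordinates,
\[
-2f_{J01}=D^{i+j+1}f_-\,(f_+^{i+1},f_-^j)-D^{i+j+1}f_+\,(f_+^i,f_-^{j+1})+\cdots.
\]
Here the exponents count repeated arguments, and the omitted terms involve derivatives of order at most $i+j$. Put
\[
\xi_{ij}=\big\langle\lambda,D^{i+j+1}f_-(q)\,(f_+(q)^{i+1},f_-(q)^j)\big\rangle.
\]

If $f_+(q)\ne0$, the $\xi_{i0}$ are independent linear coordinates on the space of derivatives. The equations $\psi=0$ and \eqref{eq:N1} can be solved successively for $\xi_{00},\dots,\xi_{40}$. Together with $\vf=0$, this gives codimension $6$.

If $f_+(q)\wedge f_-(q)\ne0$, all the $\xi_{ij}$ are independent. The equations $\psi=0$ and \eqref{eq:N2} can be solved for $\xi_{00},\xi_{10},\xi_{01},\xi_{20}$ and one of $\xi_{11},\xi_{02},\xi_{30}$. When $P\ne0$, the equations $\psi=0$ and \eqref{eq:N3} can be solved for $\xi_{00},\xi_{10},\xi_{01},\xi_{02},\xi_{03}$, because $S$ enters $\Delta$ with coefficient $P$ and $h_{---01}$ enters $\Gamma$ with coefficient $P^2$. Again the codimension is $6$.

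If $f_+(q)\wedge f_-(q)=0$, systems \eqref{eq:N2} and \eqref{eq:N3} violate (G2), so only (G2) remains. Write $e=f_+(q)\ne0$, $f_-(q)=ke$ and $G=D(f_--kf_+)(q)$. At $q$ we have
\[
-2f_{01}=Ge,\qquad2(f_{-01}-kf_{+01})=G^2e.
\]
Collinearity gives two conditions and $\vf=0$ a third. The equations $\langle\lambda,Ge\rangle=\langle\lambda,G^2e\rangle=0$ give two more, since the second does not hold identically on the hyperplane of matrices $G$ defined by the first. Finally, $A=0$ determines $\xi_{10}$. The codimension is once more at least $6$.
\end{proof}

\begin{proof}[Proof of \textup{i)} and \textup{ii)}]
Fix $(f_0,f_1)\in\mc V$ and $\bar q\in M$. By (G3), the unit sphere of $T^*_{\bar q}M$ is covered by the interiors of finitely many neighborhoods given by Theorem~\ref{t:local}. If $U$ and $\tau$ are small enough, any extremal lift with $q(0)\in U$, $|\lambda(0)|=1$ and $T\le\tau$ stays in one of them. Applying Theorem~\ref{t:local} to a distinguished lift gives i), since $40\cdot3+28=148$.

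Restrictions of time-optimal trajectories are time-optimal, so ii) follows by compactness of $[0,T]$.
\end{proof}

\begin{proof}[Proof of \textup{iii)}]
Suppose that $\mathrm{sw}(\bar q)=\infty$. Then there are time-optimal trajectories $q_k:[0,T_k]\to M$ that converge uniformly to $\bar q$ and whose numbers $N_k$ of switchings tend to infinity. Let $u_k$ be their controls and $\lambda_k$ distinguished lifts. We work in a chart around $\bar q$.

By i), the number of switchings on a time interval of given length is bounded uniformly in $k$. In particular $T_k\to\infty$. The mean velocity of $q_k$ over any interval of fixed length tends to zero, so $f_0(\bar q)+\bar uf_1(\bar q)=0$ for some $\bar u\in[-1,1]$. By (G1), $f_1(\bar q)\ne0$. Hence, on arbitrarily translated intervals of fixed length, $u_k$ converges weakly to $\bar u$.

Put $G=D(f_0+\bar uf_1)(\bar q)$. If $\lambda_k(t_k)/|\lambda_k(t_k)|\to p$, it follows that
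\begin{equation}\label{eq:limit}
\frac{\lambda_k(t_k+t)}{|\lambda_k(t_k)|}\longrightarrow pe^{-tG},\qquad\bar u\,\vf(pe^{-tG})=|\vf(pe^{-tG})|,
\end{equation}
uniformly for $t$ in any bounded interval on which the left-hand side is defined.

\smallskip
\emph{Case $|\bar u|<1$.} By \eqref{eq:limit}, $\vf$ vanishes identically along the limit. So each limit covector $p$ satisfies $\vf=\psi=0$ and $(1+\bar u)A+(1-\bar u)B=0$. By (G2), $AB<0$ at $p$. Hence there is $c>0$ such that $AB\le-c|\lambda_k|^2$ on the whole of $[0,T_k]$ for large $k$.

If $A>0>B$, there is no inner arc, by \eqref{eq:pos} and \eqref{eq:neg}. The first assertion of Lemma~\ref{l:singular} then gives $N_k\le2$.

If $A<0<B$, normalize $|\lambda_k(0)|=1$ and take $J=[0,\delta]$, with $\delta$ small and independent of $k$. The weights $\mu_k$ and $\nu_k$ converge weakly to positive constants. So for large $k$ the interior of $J$ contains four disjoint intervals with endpoints in $\supp\nu_k$ and $\int\mu_k>0$. On $J$ the function $B$ is bounded below by a positive constant independent of $k$ and of $\delta\le1$. All four intervals therefore satisfy \eqref{eq:unstable}, which contradicts Proposition~\ref{p:second}.

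\smallskip
\emph{Case $|\bar u|=1$.} By reflection let $\bar u=1$, so that $f_+(\bar q)=0$. By (G1), $T^*_{\bar q}M$ is the direct sum of real eigenspaces $E_j$ of $p\mapsto-pG$, of dimension one or two, whose eigenvalues have distinct real parts $\gamma_j$. Choose the norm so that the $E_j$ are orthogonal and $|pe^{-tG}|=e^{\gamma_jt}|p|$ on $E_j$. For $p=\sum p^{(j)}\ne0$ with $p^{(j)}\in E_j$, set
\[
F(p)=\sum_j\gamma_j|p^{(j)}|^2/|p|^2.
\]
The derivative of $F(pe^{-tG})$ is twice the variance of the $\gamma_j$ for the weights in this sum. Hence $F(pe^{-G})\ge F(p)$, with strict inequality outside $Z=\bigcup_jE_j$. For integer times $i$, put $p_{k,i}=\lambda_k(i)/|\lambda_k(i)|$. By \eqref{eq:limit},
\begin{equation}\label{eq:pseudo}
F(p_{k,i+1})=F(p_{k,i}e^{-G})+o(1)\quad\text{as }k\to\infty,\text{ uniformly in }i.
\end{equation}

At $\bar q$ the vectors $f_1$, $f_{01}=-Gf_1$ and $f_{+01}=G^2f_1$ form a basis, so $\vf(pe^{-tG})\not\equiv0$ for $p\ne0$. If $p\in E_j$ and $\dim E_j=1$, this function never vanishes. If $\dim E_j=2$, it takes negative values on $[0,L]$, for some $L\ge1$ independent of $p$.

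Call an integer $i\in[0,T_k-L]$ \emph{active} if $\vf(\lambda_k)$ vanishes somewhere in $[i,i+1]$. If $p$ is a limit of points $p_{k,i}$ with $i$ active and $k\to\infty$, then by \eqref{eq:limit} the function $\vf(pe^{-tG})$ is nonnegative on $[0,L]$ and has a zero. So $p\notin Z$. By compactness and \eqref{eq:pseudo}, there is $\delta>0$ such that, for large $k$,
\[
F(p_{k,i+1})\ge F(p_{k,i})+\delta\quad\text{for every active }i.
\]

Choose a finite set of levels, different from all the $\gamma_j$, that meets every open interval of length $\delta$ in the range of $F$. For each such level $c$ we have $F(pe^{-G})>c$ on the compact set $\{|p|=1,\ F(p)\ge c\}$. By \eqref{eq:pseudo}, for large $k$ the sequence $i\mapsto F(p_{k,i})$ never crosses a level downwards. At each active index it crosses one upwards. So the number of active indices is bounded independently of $k$.

Every switching time lies in $[i,i+1]$ for an active $i$, or in $[T_k-L-1,T_k]$. By i), $N_k$ is bounded, a contradiction.
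\end{proof}

\section{Time-optimal trajectories in dimension $n\ge4$}\label{sec:four}

In this section $\eps>0$ is a small absolute constant, to be fixed by the proofs below.

\begin{defi}\label{d:fuller}
We call $\bar\lambda\in T^*_{\bar q}M$ a \emph{Fuller covector} if
\begin{itemize}
\item[(F1)] the map $H=(h_1,h_{01},h_{001},h_{0001},h_{101},h_{0101},h_{1101}):T^*M\to\R^7$ vanishes at $\bar\lambda$ and is a submersion there;
\item[(F2)] at $\bar\lambda$ one has $|h_{10001}+1|<\eps$, and $|h_{ijk01}|<\eps$ for the other seven words $(ijk)\in\{0,1\}^3$;
\item[(F3)] $h_0(\bar\lambda)>0$ and $f_1(\bar q)\wedge f_{01}(\bar q)\ne0$.
\end{itemize}
\end{defi}

We first construct a chattering extremal through such a covector, with a lower bound on its switching function.

\begin{lemma}\label{l:exist}
Let $\bar\lambda$ be a Fuller covector. There is a trajectory $q^*$, defined near $t=0$, with control $u^*$ and an extremal lift $\lambda^*$ such that $\lambda^*(0)=\bar\lambda$ and the following holds. On each side of $0$ the trajectory consists of infinitely many adjacent bang arcs of alternating signs, which accumulate only at $0$. On each of these arcs $I$,
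\begin{equation}\label{eq:lower}
|t|\le2|I|,\qquad|\vf(t)|\ge c_0|I|^3\dist(t,\partial I),
\end{equation}
where $c_0>0$ is absolute and independent of $\eps$. Moreover, the inequalities in \textup{(F2)} hold along $\lambda^*$, and
\begin{equation}\label{eq:small}
|h_{101}(t)|\le2\eps t^2,\qquad|h_{0101}(t)|,\ |h_{1101}(t)|\le2\eps|t|.
\end{equation}
\end{lemma}

\begin{proof}
Time reversal preserves Definition~\ref{d:fuller}, so it suffices to treat $t\ge0$. For small $r_0>0$, (F1) provides initial covectors, tending to $\bar\lambda$ as $r_0\to0$, at which
\[
H=(0,\ r_0^3/10,\ r_0^2/3,\ r_0,\ 0,\ 0,\ 0).
\]
Choose $T_0>0$ such that, for any control, the solutions of the Hamiltonian system issued from these covectors satisfy the inequalities in (F2) on $[0,9T_0]$. Integration gives \eqref{eq:small} along them. Hence $y=(h_1,h_{01},h_{001},h_{0001})$ satisfies
\begin{equation}\label{eq:fuller}
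\dot y_0=y_1,\qquad\dot y_1=y_2+O(\eps t^2),\qquad\dot y_2=y_3+O(\eps t),\qquad\dot y_3=-u+O(\eps),
\end{equation}
with absolute constants.

Say that a time $t$ is \emph{good}, with scale $r\le T_0$ and sign $\varsigma=\pm1$, if $t\le2r$, $y_0(t)=0$ and
\[
(k_1,k_2,k_3):=\varsigma\Big(\frac{y_1(t)}{r^3},\frac{y_2(t)}{r^2},\frac{y_3(t)}r\Big)\in K:=\Big[\frac1{30},\frac17\Big]\times\Big[\frac15,\frac35\Big]\times\Big[\frac7{10},\frac{11}{10}\Big].
\]
The time $0$ is good, with scale $r_0$ and sign $+1$. Starting from a good time $t$, apply the control $u=\varsigma$. By \eqref{eq:fuller}, for $0\le s\le7$ and $0\le j\le3$,
\[
\varsigma\,r^{j-4}y_j(t+rs)=\chi^{(j)}(s)+O(\eps),\qquad\chi(s)=k_1s+\frac{k_2s^2}2+\frac{k_3s^3}6-\frac{s^4}{24}.
\]

The polynomial $\chi$ has a single positive root $\rho$. It is determined by $w_1+w_2+w_3=1$, where $w_1=24k_1/\rho^3$, $w_2=12k_2/\rho^2$ and $w_3=4k_3/\rho$. On $K$ this gives $2.8<\rho<6$. Furthermore,
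\begin{gather*}
-\frac{\chi'(\rho)}{\rho^3}=\frac{4-w_1-2w_2-3w_3}{24}\in\Big[\frac1{24},\frac18\Big],\\
-\frac{\chi''(\rho)}{\rho^2}=\frac12-\frac{w_2}{12}-\frac{w_3}4\in\Big[\frac14,\frac12\Big],\qquad-\frac{\chi'''(\rho)}\rho=1-\frac{w_3}4\in\Big[\frac34,1\Big].
\end{gather*}
The product of these three intervals lies in the interior of $K$. The roots $0$ and $\rho$ of $\chi$ are simple, uniformly on $K$. So for small $\eps$ the next zero of $y_0$ is $t+\ell$, with $2r<\ell<7r$, and
\[
\varsigma y_0\ge c_0\ell^3\dist(\cdot,\{t,t+\ell\})\quad\text{on }[t,t+\ell].
\]
Since $t\le2r\le\ell$, the time $t+\ell$ is good with scale $\ell$ and sign $-\varsigma$, provided that $t+\ell\le T_0$.

Iterating, we obtain an extremal defined up to a switching time beyond $T_0$, all of whose arcs satisfy \eqref{eq:lower}. Its first switching occurs before $7r_0$. After the first step we have $r\le t\le2r$, so the ratio of consecutive switching times lies in $[2,8]$. Number these times backwards from the last one and let $r_0\to0$. Along a diagonal subsequence they all converge. The controls then converge almost everywhere and the lifts converge uniformly, and the limit has the stated properties.
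\end{proof}

Below, $C_0$ denotes absolute constants independent of $\eps$. Choose switching times $T_-<0<T_+$ of $q^*$. For any control $u$ on $[T_-,T_+]$, set
\[
v(t)=\int_{T_-}^t(u-u^*),\qquad w(t)=\int_{T_-}^tv,\qquad\mc E=\int_{T_-}^{T_+}\big(|\vf|\,|u-u^*|+w^2\big).
\]
Here and below, $\vf$, $\psi$ and the $h_I$ are evaluated along $\lambda^*$. The next inequality will absorb the terms of indefinite sign in the expansion of the endpoint map.

\begin{lemma}\label{l:interp}
We have $\displaystyle\int_{T_-}^{T_+}(t^2v^2+v^4)\le C_0\mc E+2|wv^3|(T_+)$.
\end{lemma}

\begin{proof}
Let $I$ be a bang arc of $q^*$, of length $\ell$, and put $\omega=\int_I|u-u^*|$. Since $|u-u^*|\le2$, the points within distance $\omega/8$ of $\partial I$ carry at most half of this integral. By \eqref{eq:lower},
\[
\int_I|\vf|\,|u-u^*|\ge c_0\ell^3\omega^2/16.
\]
If $k=\inf_I|v|$, then $\int_Iw^2\ge k^2\ell^3/12$, and $|v|\le k+\omega$ on $I$. Therefore
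\[
\int_It^2v^2\le8\ell^3(k^2+\omega^2)\le C_0\int_I\big(|\vf|\,|u-u^*|+w^2\big).
\]
Summing over the arcs bounds the first term. For the second, integrate by parts:
\[
\int v^4=(wv^3)(T_+)-3\int wv^2(u-u^*)\le|wv^3|(T_+)+\frac12\int v^4+18\int w^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:opt}
If $\delta=T_+-T_-$ is small enough, then $q^*|_{[T_-,T_+]}$ is the only admissible trajectory that joins $q^*(T_-)$ to $q^*(T_+)$ in time at most $\delta$.
\end{proposition}

\begin{proof}
For small $\delta$, all admissible trajectories issued from $q^*(T_-)$ stay for time $\delta$ in a fixed chart, at distance $O(\delta)$ from $\bar q$. We work in this chart. The constants $C$, and those in $O(\cdot)$, may depend on the system but not on $\delta$ or on the control.

Let $q(\cdot)$ be the trajectory of a control $u$ on $[T_-,T_+]$ with $q(T_-)=q^*(T_-)$, and put $d=q(T_+)-q^*(T_+)$. The main estimate is
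\begin{equation}\label{eq:coercive}
\langle\lambda^*(T_+),d\rangle\le-\tfrac14\mc E+C|d|^2.
\end{equation}
To prove it, we write $\mc G=\int(w^2+t^2v^2+v^4)$, and note that $|v|\le2\delta$ and $|w|\le\delta^2$.

\smallskip
\emph{Step 1: change of variables.} Let $F=f_0+u^*f_1$, and let $e^{sX}$ denote the flow of a vector field $X$. Define $z(t)$ by
\[
q(t)=e^{v(t)f_1}\big(e^{-w(t)f_{01}}(z(t))\big).
\]
Then $z(T_-)=q^*(T_-)$, and $z$ is an integral curve of the time-dependent field
\[
(e^{wf_{01}})_*\big((e^{-vf_1})_*F+vf_{01}\big)=:F+\mc R.
\]
Since
\[
(e^{-vf_1})_*F=F-vf_{01}-\frac{v^2}2f_{101}-\frac{v^3}6f_{1101}-\frac{v^4}{24}f_{11101}+O(|v|^5),
\]
Taylor's formula in $w$ gives, in the $C^1$ norm,
\begin{equation}\label{eq:R}
\begin{aligned}
\mc R={}&w[F,f_{01}]+\frac{w^2}2[f_{01},[f_{01},F]]-\frac{v^2}2f_{101}-\frac{v^3}6f_{1101}-\frac{v^4}{24}f_{11101}\\
&+\frac{wv^2}2[f_{01},f_{101}]+O\big(|w|^3+w^2v^2+|w||v|^3+|v|^5\big).
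\end{aligned}
\end{equation}
The remainder is $O(\delta(w^2+v^4))$. By the Jacobi identity,
\[
[f_{01},f_{101}]=f_{01101}-f_{10101},\qquad[f_{01},[f_{01},F]]=f_{10001}-f_{01001}-u^*[f_{01},f_{101}].
\]
Also $\langle\lambda^*,[F,f_{01}]\rangle=\dot\psi$. Using (F2), \eqref{eq:small} and $2|t||v|^3\le t^2v^2+v^4$, we obtain
\begin{equation}\label{eq:pair}
\langle\lambda^*,\mc R(q^*)\rangle\le w\dot\psi-\tfrac12w^2+(C_0\eps+C\delta)(w^2+t^2v^2+v^4).
\end{equation}

\smallskip
\emph{Step 2: integration.} Put $\zeta=z-q^*$. Since $\mc R=O(|w|+v^2)$ in $C^1$, the Gronwall and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:zeta}
\sup|\zeta|^2\le C\Big(\int(|w|+v^2)\Big)^2\le C\delta\,\mc G.
\end{equation}
By the adjoint equation $\dot\lambda^*=-\lambda^*DF(q^*)$,
\[
\frac d{dt}\langle\lambda^*,\zeta\rangle=\langle\lambda^*,\mc R(q^*)\rangle+O\big(|\zeta|^2+|\zeta|(|w|+v^2)\big).
\]
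The integral of the error term is $O(\delta\mc G)$, by \eqref{eq:zeta}. Two integrations by parts, together with $u^*=\operatorname{sgn}\vf$, give
\[
\int w\dot\psi=(w\psi-v\vf)(T_+)-\int|\vf|\,|u-u^*|.
\]
Integrating \eqref{eq:pair}, we therefore find
\begin{equation}\label{eq:integrated}
\big(\langle\lambda^*,\zeta\rangle+v\vf-w\psi\big)(T_+)\le-\tfrac12\mc E+(C_0\eps+C\delta)\mc G.
\end{equation}

\smallskip
\emph{Step 3: boundary terms.} At time $T_+$ we have
\begin{equation}\label{eq:d}
d=\zeta+vf_1(q^*)-wf_{01}(q^*)+O(|\zeta|^2+v^2+w^2).
\end{equation}
As $f_1$ and $f_{01}$ are independent near $\bar q$, this and \eqref{eq:zeta} imply
\[
(v^2+w^2)(T_+)\le C|d|^2+C\delta\,\mc G.
\]
By \eqref{eq:d}, the left-hand side of \eqref{eq:integrated} thus differs from $\langle\lambda^*(T_+),d\rangle$ by $O(|d|^2+\delta\mc G)$. Lemma~\ref{l:interp} gives $\mc G\le C_0\mc E+C|d|^2+C\delta\mc G$, and hence $\mc G\le2C_0\mc E+C|d|^2$ for small $\delta$. Substituting in \eqref{eq:integrated} proves \eqref{eq:coercive}, provided that $\eps$ is below an absolute constant and $\delta$ is small.

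\smallskip
\emph{Step 4: optimality.} Suppose that a trajectory leaving $q^*(T_-)$ at time $T_-$ reaches $q^*(T_+)$ at time $T_+-s$, where $0\le s\le\delta$. Extend it up to $T_+$ with the control $u=0$. Then $d=s\,(f_0(\bar q)+O(\delta))$, and \eqref{eq:coercive} yields
\[
\tfrac12h_0(\bar\lambda)\,s+\tfrac14\mc E\le Cs^2\le C\delta s.
\]
Since $h_0(\bar\lambda)>0$, for small $\delta$ this forces $s=0$ and $\mc E=0$. Thus $w\equiv0$, and $u=u^*$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:four}]
Let $\mc W$ be the set of pairs that have a Fuller covector. For each of them, Lemma~\ref{l:exist} and Proposition~\ref{p:opt} provide the required trajectory. The endpoints of its bang arcs are switching times because $f_1\ne0$ near $\bar q$.

A zero at which a map is a submersion persists under $C^1$-small perturbations. The map $H$ involves three derivatives of the pair, and (F2) and (F3) are open conditions involving at most four. So $\mc W$ is open in the $C^4$ topology.

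To see that $\mc W$ is not empty, take coordinates $(x,y,z,s,\dots)$ on $\R^n$, with dual coordinates $(p_x,p_y,p_z,p_s,\dots)$. For $0<\eta<\eps$, let
\[
f_1=\partial_x,\qquad f_0=x\partial_y+y\partial_z+(1-L)\partial_s,\qquad L=\frac{y^2}2+\eta\Big(\frac{zx^2}2+\frac{sx^3}6\Big).
\]
Let $\bar\lambda=ds$ at the origin. Here $h_{1I}=\partial_xh_I$, while $h_{0I}$ is the derivative of $h_I$ along $\vec h_0$, whose flow leaves $x$ constant. We compute
\begin{gather*}
h_1=p_x,\qquad h_{01}=-p_y+\eta\big(zx+\tfrac12sx^2\big)p_s,\\
h_{001}=p_z-yp_s+\eta xyp_s+O(x^2),\qquad h_{0001}=-xp_s+O(x^2),\\
h_{101}=\eta(z+sx)p_s,\qquad h_{0101}=\eta\big(y+x(1-L)\big)p_s+O(x^2),\qquad h_{1101}=\eta sp_s.
\end{gather*}
These seven functions vanish at $\bar\lambda$. Their differentials there are
\[
dp_x,\quad-dp_y,\quad dp_z-dy,\quad-dx,\quad\eta\,dz,\quad\eta(dx+dy),\quad\eta\,ds,
\]
which are independent. At $\bar\lambda$ we have $\vec h_0=\partial_s$ and $\vec h_1=\partial_x$. Hence $h_{10001}=-1$, $h_{10101}=h_{11001}=h_{01101}=\eta$, and the other four functions $h_{ijk01}$ vanish. Finally, $h_0(\bar\lambda)=1$ and $f_{01}(0)=-\partial_y$. So $\bar\lambda$ is a Fuller covector.

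Given any pair on $M$, an arbitrarily small perturbation makes $f_0$ and $f_1$ independent at some point. Choose coordinates centered there in which their values at the origin are $\partial_s$ and $\partial_x$. The model has the same values at the origin. Gluing it in with a cutoff function on a small ball is therefore a $C^0$-small perturbation, and the resulting pair belongs to $\mc W$.
\end{proof}

\end{document}
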